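\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\bH}{\mathbf H}
\newcommand{\1}{\mathbf 1}
\newcommand{\crea}{\varepsilon^+}
\newcommand{\bE}{\bar E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dive}{div}

\title{The lent particle method for operators:\\ smooth density of states for Poisson Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lent particle method of Bouleau and Denis yields smooth densities for finite dimensional functionals of a Poisson measure. We carry it over to a functional whose values are operators: the Schr\"odinger operator with a repulsive Poisson potential of intensity $\lambda$ and coupling $g$. In every dimension we prove that its density of states is $C^\infty$ at all energies $E>C(g\lambda+(g\lambda)^4)$, with bounds which remain uniform as the disorder vanishes. It is real analytic when the impurities have an analytic profile of power type. Localization is not used, and for $d\geq3$ this region is one where the states are expected to be extended. The low density expansion is shown to hold pointwise to all orders, and to converge in the analytic case.
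\end{abstract}

\section{Introduction}

A central purpose of the Malliavin calculus with jumps is to decide when a functional of a Poisson measure has a smooth density (cf. \cite{BGJ}). Bouleau and Denis gave this calculus a simple form: one adds a particle to the configuration, differentiates, and takes the particle back (cf. \cite{BD1}). By iterating the operation they proved in \cite{BD2} that a smooth random vector with a nondegenerate carr\'e du champ has a $C^\infty$ density.

One of the oldest distributions attached to a Poisson measure escapes such criteria. It is the density of states of
\begin{equation}\label{H}
H_\omega=-\Delta+g\sum_{x\in\omega}u(\cdot-x)\qquad\mbox{on }L^2(\R^d),
\end{equation}
the Hamiltonian of an electron among impurities placed at the points of a Poisson cloud $\omega$ of intensity $\lambda$. This distribution of the energy involves infinitely many eigenvalues and infinitely many particles at once. It is expected to be regular, and the low temperature expansions of solid state physics presuppose that it is (cf. \cite{LMW}).

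For Anderson models with regular coupling constants, smoothness has been proved in dimension one \cite{ST}, at strong disorder or in the region of localization \cite{CFS,DKM}, on trees \cite{AK}, and for certain heavy-tailed laws such as the Cauchy law (cf. \cite{DFS}). Much less is known at weak disorder in dimension $d\geq2$. There the recent works \cite{FH1,FH2} give H\"older bounds, uniform in the disorder, for the \emph{integrated} density of states on the lattice, and Lipschitz bounds for special laws. The Poisson model has no coupling constants to average over, and localization at low energy had to be proved without an a priori Wegner estimate \cite{GHK}. Its expansions at low density or weak coupling are known after smoothing in the energy \cite{Klopp,HK}. We know of no earlier smoothness result for \eqref{H} when $d\geq2$.

We prove that, for a smooth potential $u\geq0$ which decreases along rays in the sense of hypothesis (U) below, the density of states is a $C^\infty$ function of $(E,\lambda)$ in the region
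\[
E>0,\qquad 0\leq g\lambda<c_0E(1+E)^{-3/4},
\]
where $c_0>0$ depends only on $d$ and $u$ (Theorem \ref{main}). The region contains all high energies at any given disorder, and any given positive energy at low density or weak coupling. For profiles such as $u(y)=(1+|y|^2)^{-\alpha/2}$, $\alpha>d$, the density is real analytic there (Theorem \ref{analytic}). Energies below the threshold are not treated.

We regard the family $(H_\omega)$ as one operator on $L^2(\Omega\times\R^d)$, as in the augmented space formalism of \cite{Mook}, and differentiate it along the simultaneous dilation of the electron and of the cloud. A dilation changes the intensity, which in infinite volume is a singular change of measure. Lending a particle turns this change into a term which is linear in the annihilation operator and is controlled by the potential energy. The remaining terms are positive, and their positivity replaces the nondegeneracy of the carr\'e du champ.

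Several ideas are borrowed. The positivity of the dilation commutator for a repulsive potential goes back to Lavine \cite{Lavine}. The passage from a positive commutator to smoothness is that of Mourre \cite{Mourre} and Jensen, Mourre and Perry \cite{JMP}, and complex dilations are due to Aguilar and Combes \cite{AC}. Sznitman \cite{Sz} dilated a cloud of obstacles to spread the law of a principal eigenvalue. The closest work is that of Duerinckx and Shirley \cite{DS}, who built conjugate operators on the probability space by Malliavin calculus. In their Gaussian setting the commutator with the potential is not relatively bounded, and the results are approximate ones, valid on long but finite time scales. What is new here is an exact positive commutator estimate on the Poisson space (Proposition \ref{nondeg}).

Part 2 contains the hypotheses and an approximation of the density of states. In Part 3 the Hamiltonian is written on the upper space, that is, on the space of functionals of the cloud. Part 4 establishes the nondegeneracy and Part 5 the criterion of smoothness. The main theorem is proved in Part 6, and Part 7 deals with the low density expansion and with analyticity.

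\section{Notation and hypotheses}

\subsection{Hypotheses on the single-site potential}

Let $d\geq1$ and let $u\in C^\infty(\R^d)$ be nonnegative and not identically zero. We write $D=y\cdot\nabla$ and assume throughout:

\medskip
\noindent\underline{Hypothesis (U)}.
\begin{enumerate}
\item There is $\alpha>d$ such that $|\partial^\beta u(y)|\leq C_\beta(1+|y|)^{-\alpha-|\beta|}$ for every multi-index $\beta$.
\item There is $\kappa>0$ such that $-Du(y)\geq\kappa\,(|y|^2\wedge1)\,u(y)$ for all $y$.
\end{enumerate}
Thus $u$ decreases along each ray from its maximum $u(0)>0$. Examples are the Gaussian $e^{-|y|^2}$, the bump $e^{-1/(1-|y|^2)}\1_{\{|y|<1\}}$, and
\[
\rho(y)=(1+|y|^2)^{-\alpha/2}.
\]
For analyticity we shall use a stronger assumption.

\medskip
\noindent\underline{Hypothesis (\=U)}. (U) holds and there is $A$ such that $|D^ju|\leq A^jj!\,u$ for all $j\geq1$.

\medskip
\noindent The function $\rho$ satisfies (\=U) by Cauchy's estimates, since $\rho(e^sy)/\rho(y)$ is holomorphic in $|s|\leq1/4$ and bounded there uniformly in $y$.

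For $0\leq\theta\leq1$ we set $u_\theta=u+\theta\rho$. These functions satisfy (U) with constants independent of $\theta$. The added tail allows the derivatives of the potential to be dominated by the potential itself.

\begin{Le}\label{tail}
For all $j\geq1$ and $\delta>0$ there is $C_{j,\delta}$ such that $|D^ju_\theta|\leq C_{j,\delta}\,\theta^{-\delta}u_\theta$ for $0<\theta\leq1$.
\end{Le}

\begin{proof}
Fix $y$ and let $G(t)=u(e^ty)$ for $t\geq0$. Then $0\leq G\leq u(y)$ and $|G^{(n)}|\leq C_n\rho(y)$ for every $n$. For $n>j$ the Landau--Kolmogorov inequality on the half-line gives
\[
|D^ju(y)|=|G^{(j)}(0)|\leq C\,u(y)^{1-j/n}\rho(y)^{j/n}\leq C\theta^{-j/n}u_\theta(y).
\]
Take $n\geq j/\delta$ and use $|D^j\rho|\leq C_j\rho$.
\end{proof}

\subsection{The density of states}

Let $\omega$ be a Poisson process on $\R^d$ with intensity $\lambda\geq0$, defined on $(\Omega,\bbP)$, and let $g>0$. We put
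\[
m=g\lambda .
\]
The potential in \eqref{H} is almost surely continuous and nonnegative, and $H_\omega$ is defined by its quadratic form. The density of states is the measure $N$ given by
\[
\int f\,dN=\E\,\Tr\big(\1_\Lambda f(H_\omega)\1_\Lambda\big),\qquad\Lambda=[0,1]^d.
\]
We use two classical facts (cf. \cite{PF}). First, $N(E)=N(]-\infty,E])$ is the limit of the normalized Dirichlet counting functions at its points of continuity, so it decreases when $u$ increases. Second, by the Feynman--Kac formula, $\E\,e^{-H_\omega}$ is the convolution with
\begin{equation}\label{FK}
p(y)=\frac{e^{-|y|^2/4}}{(4\pi)^{d/2}}\;\mathbf E\exp\Big(-\lambda\int_{\R^d}\big(1-e^{-g\int_0^1u(\beta_t+ty-x)\,dt}\big)\,dx\Big),
\end{equation}
where $\beta$ is the Brownian bridge with generator $\Delta$ from $0$ to $0$ in time $1$. Moreover $\int e^{-E}dN(E)=p(0)$.

We write $H^\theta_\omega$, $N_\theta$, $p_\theta$ for the objects built with $u_\theta$. For $K\geq1$ let $\varphi_K(y)=\pi^{-d/2}K^de^{-K^2|y|^2}$, and define a measure $\mu_{K,\theta}$ by
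\[
\int f\,d\mu_{K,\theta}=\E\,\langle\varphi_K,f(H^\theta_\omega)\varphi_K\rangle .
\]
Inner products are linear in the second argument.

\medskip
\noindent{\bf Convention.} Constants may depend on $d$, on $u$, on an upper bound for $m$ and on the interval of energies considered. Unless indicated, they do not depend on $g$, $K$ or $\theta$. Constants written $c_*$ or $C_*$ depend on $d$ and $u$ only.

\begin{Le}\label{approx}
If $I$ is a bounded interval and $f\in C_c^1(I)$, then
\[
\Big|\int f\,dN-\int f\,d\mu_{K,\theta}\Big|\leq C(K^{-1}+\theta)\|f\|_{C^1}.
\]
\end{Le}

\begin{proof}
We have $N(E)\geq N_\theta(E)$, and by \eqref{FK}
\[
\int_0^\infty e^{-E}\big(N(E)-N_\theta(E)\big)\,dE=p(0)-p_\theta(0)\leq m\theta\|\rho\|_1 .
\]
An integration by parts gives $|\int f\,dN-\int f\,dN_\theta|\leq C\theta\|f'\|_\infty$.

For bounded $f\geq0$, the operator $\E f(H^\theta_\omega)$ is nonnegative and commutes with translations. It is therefore a Fourier multiplier $q_f\geq0$, and
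\[
\int f\,dN_\theta=(2\pi)^{-d}\int q_f,\qquad \int f\,d\mu_{K,\theta}=(2\pi)^{-d}\int\hat\varphi_K^2\,q_f .
\]
Since $0\leq\hat\varphi_K\leq1$, the measure $N_\theta-\mu_{K,\theta}$ is positive. Its integral against $e^{-E}$ is $p_\theta(0)-\int p_\theta\,(\varphi_K*\varphi_K)$. This is at most $C/K$, because \eqref{FK} shows that $p_\theta$ is Lipschitz with constant $C_*(1+m\|\nabla u_\theta\|_1)$. Hence $(N_\theta-\mu_{K,\theta})(I)\leq C/K$.
\end{proof}

\section{Definition of the Hamiltonian on the upper space}

\subsection{Lending a particle}

Let $\cF=\bigoplus_{n\geq0}L^2_{\rm sym}((\R^d)^n)$ be the Fock space over Lebesgue measure and $\1$ its vacuum vector. The annihilation operator is
\[
(a_x\Phi)_n(x_1,\dots,x_n)=\sqrt{n+1}\;\Phi_{n+1}(x,x_1,\dots,x_n),
\]
with $\|a_x\Phi\|=+\infty$ when this sequence is not in $\cF$. As in \cite{BD2}, we set $\crea_xF(\omega)=F(\omega\cup\{x\})$. For $\lambda>0$ the chaos expansion is the unitary map $J_\lambda:L^2(\bbP)\to\cF$ given by
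\[
(J_\lambda F)_n(x_1,\dots,x_n)=\frac{\lambda^{n/2}}{\sqrt{n!}}\;\E\big[(\crea_{x_1}-I)\cdots(\crea_{x_n}-I)F\big]
\]
(cf. \cite{Last}). It sends the constant $1$ to $\1$. The next identity is the quadratic form version of the description of the Poisson process in \cite{HP}.

\begin{Le}\label{lent}
For $F\in L^2(\bbP)$ and Borel $v\geq0$ we have, in $[0,+\infty]$,
\[
\E\Big[|F|^2\sum_{x\in\omega}v(x)\Big]=\int v(x)\,\|(a_x+\sqrt\lambda)J_\lambda F\|^2\,dx .
\]
\end{Le}

\begin{proof}
By linearity and monotone convergence we may take $v=\1_S$ with $S$ bounded. By the Mecke formula the left side is $\lambda\int_S\E|\crea_xF|^2dx$. The function $\crea_xF-F$ is square integrable on $S\times\Omega$ if and only if $\int_S\|a_xJ_\lambda F\|^2dx<\infty$, and in that case $a_xJ_\lambda F=\sqrt\lambda\,J_\lambda(\crea_xF-F)$ for almost every $x\in S$. This is the standard identification of the difference operator with the annihilation operator \cite{Last}, applied to $\omega\cap S$ with the rest of the cloud as a parameter. Hence $(a_x+\sqrt\lambda)J_\lambda F=\sqrt\lambda\,J_\lambda\crea_xF$, and the result follows.
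\end{proof}

\subsection{The quadratic form}

In the rest of Part 3 and in Part 4 we take $0<\theta\leq1$, or $\theta=0$ if (\=U) holds. We write
\[
v=u_\theta,\qquad w=-Dv,\qquad M_j=\sup|D^jv|/v<\infty .
\]
Let $\cH=L^2(\R^d;\cF)$, and let $\cQ$ be the dense subspace on which
\[
\|\Psi\|_\cQ^2=\|\Psi\|^2+\|\nabla_y\Psi\|^2+g\iint v(y-x)\|a_x\Psi(y)\|^2\,dx\,dy
\]
is finite. It is a Hilbert space, since $\nabla_y$ and $a$ are closed. We denote by $\|\cdot\|_*$ the norm of the antidual $\cQ^*$, and we identify bounded forms on $\cQ$ with operators from $\cQ$ to $\cQ^*$.

For $\sigma\in\R$ and a weight $k\geq0$ we put
\[
P_k(\Psi)=\iint k(y-x)\,\|(\sqrt g\,a_x+\sigma)\Psi(y)\|^2\,dx\,dy,\qquad h_\sigma(\Psi)=\|\nabla_y\Psi\|^2+P_v(\Psi).
\]
As $v$ is integrable, $h_\sigma(\Psi)+\|\Psi\|^2$ is equivalent to $\|\Psi\|_\cQ^2$, with constants depending only on $d$, $u$ and a bound for $|\sigma|$. So $h_\sigma$ is a closed form on $\cQ$. Let $\bH_\sigma$ be the associated self-adjoint operator.

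\begin{Pro}\label{rep}
(i) Let $\lambda>0$ and $\sigma=\sqrt m$, and identify $\cH$ with $L^2(\bbP;L^2(\R^d))$ through $J_\lambda$. Then
\[
P_k(\Psi)=\E\int g\sum_{x\in\omega}k(y-x)\,|\Psi_\omega(y)|^2\,dy,
\]
and $\bH_\sigma$ is the direct integral of the operators $H^\theta_\omega$.

(ii) Whenever $\sigma^2=m\geq0$, the measure $\mu_{K,\theta}$ is the spectral measure of $\bH_\sigma$ at the vector $\varphi_K\1$.
\end{Pro}

\begin{proof}
The formula in (i) is Lemma \ref{lent} for each $y$. It shows that $h_\sigma$ is the expectation of the forms of the $H_\omega^\theta$, on its maximal domain. This proves (i), and (ii) for $\sigma>0$. The parity operator $(\Psi_n)\mapsto((-1)^n\Psi_n)$ exchanges $h_\sigma$ and $h_{-\sigma}$ and fixes $\varphi_K\1$, which gives (ii) for $\sigma<0$. If $\sigma=0$, the sector $n=0$ reduces $\bH_0$, which acts there as $-\Delta$.
\end{proof}

\subsection{Dilations}

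We consider on $\cH$ the unitary group
\[
(U_s\Psi)_n(y;x_1,\dots,x_n)=e^{d(n+1)s/2}\,\Psi_n(e^sy;e^sx_1,\dots,e^sx_n),\qquad s\in\R .
\]
It commutes with the parity operator. We set $h_{s,\sigma}(\Psi)=h_\sigma(U_s\Psi)$ and $h^{(j)}_\sigma=\partial_s^jh_{s,\sigma}|_{s=0}$.

\begin{Le}\label{dil}
The group $U_s$ preserves $\cQ$, and
\begin{equation}\label{hs}
h_{s,\sigma}(\Psi)=e^{2s}\|\nabla_y\Psi\|^2+\iint v(e^{-s}(y-x))\,\|(\sqrt g\,a_x+\sigma e^{-ds/2})\Psi(y)\|^2\,dx\,dy .
\end{equation}
The map $(s,\sigma)\mapsto h_{s,\sigma}$ is $C^\infty$ in the norm of bounded forms on $\cQ$. For all $j,l\geq0$ and bounded $\sigma$,
\begin{equation}\label{bounds}
\|\partial_\sigma^lh^{(j)}_\sigma\|\leq C_j(1+M_1+\dots+M_j).
\end{equation}
Moreover
\begin{equation}\label{first}
h^{(1)}_\sigma(\Psi)=2\|\nabla_y\Psi\|^2+P_w(\Psi)-d\sigma\Re\iint v(y-x)\,\langle\Psi(y),(\sqrt g\,a_x+\sigma)\Psi(y)\rangle\,dx\,dy .
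\end{equation}
\end{Le}

\begin{proof}
With $x'=e^sx$ and $y'=e^sy$ we have
\[
\|(\sqrt g\,a_x+\sigma)(U_s\Psi)(y)\|^2=e^{2ds}\|(\sqrt g\,a_{x'}+\sigma e^{-ds/2})\Psi(y')\|^2,
\]
so \eqref{hs} is a change of variables. Next,
\begin{equation}\label{vs}
|\partial_s^j\,v(e^{-s}y)|\leq M_j\,v(e^{-s}y)\leq M_j\,e^{M_1|s|}\,v(y),
\end{equation}
with $M_0=1$. In particular $U_s$ preserves $\cQ$. Expand the square in \eqref{hs}. The coefficient of $\sigma^2$ is $\|v\|_1\|\Psi\|^2$. If $|k|\leq Mv$, the two other terms are controlled by
\[
g\iint|k|\,\|a_x\Psi(y)\|^2\leq M\|\Psi\|_\cQ^2,\qquad
\sqrt g\iint|k|\,\|\Psi(y)\|\,\|a_x\Psi(y)\|\leq M\|v\|_1^{1/2}\|\Psi\|_\cQ^2 .
\]
Together with \eqref{vs} and Taylor's formula, this gives the smoothness in norm and \eqref{bounds}. Differentiating \eqref{hs} at $s=0$ gives \eqref{first}.
\end{proof}

\noindent{\bf Remark:} The last term of \eqref{first} is the whole effect of the change of intensity. It involves only a particle lent within the range of the potential felt by the electron, so no volume factor appears.

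\section{Two inequalities and the nondegeneracy}

\subsection{An inequality for a fixed configuration}

Since $w(0)=0$, the term $P_w$ does not control the potential energy near the centre of an impurity, and arbitrarily many impurities may be stacked at one place. The kinetic energy compensates for this. Put
\[
V=g\sum_{x\in\omega}v(\cdot-x),\qquad W=g\sum_{x\in\omega}w(\cdot-x).
\]

\begin{Le}\label{unc}
Let $\omega$ be a locally finite configuration such that $V$ is locally bounded, and let $H=-\Delta+V$. For every $\bE\geq1$ and every $\psi$ in the form domain of $H$,
\[
\Big\langle\psi,\frac{\bE H}{\bE+H}\,\psi\Big\rangle\leq C_*\sqrt{\bE}\,\Big(\|\nabla\psi\|^2+\int W|\psi|^2\Big).
\]
\end{Le}

\begin{proof}
Choose $r_0\leq1$ such that $u\geq u(0)/2$ on the ball $B(0,r_0)$. On this ball $w\geq c_*|y|^2$. Take $\zeta\in C_c^\infty(B(0,r_0))$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B(0,r_0/2)$, and let $b=\zeta^2$. By (U),
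\[
v\leq C_*(b+w),\qquad b|y|^2+|Db|\leq C_*w,\qquad|\nabla b|^2\leq C_*bw .
\]
We introduce the locally finite sums
\[
B(y)=g\sum_{x\in\omega}b(y-x),\qquad X(y)=g\sum_{x\in\omega}b(y-x)\,(y-x).
\]
The preceding bounds and the Cauchy--Schwarz inequality give
\begin{equation}\label{BX}
V\leq C_*(B+W),\qquad\dive X\geq B-C_*W,\qquad|X|^2+|\nabla B|^2\leq C_*BW .
\end{equation}
Hence the vector field $Y=X/\sqrt{1+B}$ satisfies
\[
|Y|^2\leq C_*W,\qquad\dive Y=\frac{\dive X}{\sqrt{1+B}}-\frac{X\cdot\nabla B}{2(1+B)^{3/2}}\geq\frac B{\sqrt{1+B}}-C_*W .
\]
If $\psi$ has compact support, then
\[
\int|\psi|^2\dive Y=-2\Re\int\bar\psi\,Y\cdot\nabla\psi\leq\|\nabla\psi\|^2+\int|Y|^2|\psi|^2 .
\]
By truncation and Fatou's lemma we obtain, for every $\psi$ in the form domain,
\begin{equation}\label{hardy}
\int\frac B{\sqrt{1+B}}\,|\psi|^2\leq C_*\Big(\|\nabla\psi\|^2+\int W|\psi|^2\Big).
\end{equation}

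By the spectral theorem, the left side in the statement is the minimum over $\phi$ of
\[
\|\nabla\phi\|^2+\int V|\phi|^2+\bE\,\|\psi-\phi\|^2 .
\]
Take $\phi=\chi\psi$ with $\chi=\bE/(\bE+B)$. By \eqref{BX} we have $|\nabla\chi|^2\leq C_*W$ and
\[
V\chi^2+\bE(1-\chi)^2\leq C_*\big(W+B\wedge\bE\big)\leq C_*\Big(W+\sqrt{\bE}\,\frac B{\sqrt{1+B}}\Big).
\]
It remains to apply \eqref{hardy}.
\end{proof}

\subsection{Positivity of the first derivative}

\begin{Pro}\label{nondeg}
There is $c_0>0$, depending only on $d$ and $u$, with the following property. For every compact subset of
\[
\cO'=\big\{(E,\sigma)\in\R^2:\ E>0,\ \sigma^2<c_0E(1+E)^{-3/4}\big\}
\]
there is $\gamma\in\,]0,1]$, independent of $g$ and $\theta$, such that for $(E,\sigma)$ in this subset
\begin{equation}\label{ND}
h_\sigma^{(1)}(\Psi)\geq\gamma\|\Psi\|_\cQ^2-\gamma^{-1}\|(h_\sigma-E)\Psi\|_*^2,\qquad\Psi\in\cQ .
\end{equation}
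\end{Pro}

\begin{proof}
By parity and by continuity in $\sigma$, it is enough to treat $\sigma>0$ with a uniform $\gamma$. We use Proposition \ref{rep} (i) with $m=\sigma^2$ and $\lambda=m/g$. Put $\bE=1+E$ and
\[
\cD=\big\|(\bH_\sigma-E)(1+\bH_\sigma)^{-1/2}\Psi\big\|^2 .
\]
This is the square of the norm of $(h_\sigma-E)\Psi$ dual to $h_\sigma+1$, so $\cD\leq C\|(h_\sigma-E)\Psi\|_*^2$. For $\xi\geq0$,
\[
\frac{\bE\xi}{\bE+\xi}\geq\frac E3-C\,\frac{(\xi-E)^2}{1+\xi},\qquad\xi\leq2E+C\,\frac{(\xi-E)^2}{1+\xi},
\]
with $C$ locally bounded in $E>0$. Indeed, the last term is not needed when $\xi\geq E/2$ in the first inequality, or when $\xi\leq2E$ in the second. The spectral theorem and the expectation of Lemma \ref{unc} therefore give
\begin{align}
\|\nabla_y\Psi\|^2+P_w(\Psi)&\geq c_*E\bE^{-1/2}\|\Psi\|^2-C\cD,\label{low}\\
h_\sigma(\Psi)&\leq2E\|\Psi\|^2+C\cD .\label{up}
\end{align}

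Let $T$ be the last term of \eqref{first}, and let $0<r\leq1$. By (U),
\[
\int_{|y|>r}\frac{v^2}w\leq C_*\int_{|y|>r}\frac{v}{|y|^2\wedge1}\leq\frac{C_*}r,\qquad\int_{|y|\leq r}v\leq C_*r .
\]
Split $T$ according to whether $|y-x|>r$ or not, and apply the Cauchy--Schwarz inequality to each part. With \eqref{up} we get
\begin{align*}
|T|&\leq C_*\sigma\|\Psi\|\Big(r^{-1/2}P_w(\Psi)^{1/2}+r^{1/2}h_\sigma(\Psi)^{1/2}\Big)\\
&\leq\tfrac12P_w(\Psi)+C_*\Big(\frac mr+\sqrt{mrE}\Big)\|\Psi\|^2+C\cD .
\end{align*}
Choose $r=\bE^{-1/4}$. Since $m<c_0E\bE^{-3/4}$,
\[
\frac mr+\sqrt{mrE}\leq(c_0+\sqrt{c_0})\,E\bE^{-1/2}.
\]
If $c_0$ is small enough, in terms of $d$ and $u$ only, then \eqref{first} and \eqref{low} yield
\[
h^{(1)}_\sigma(\Psi)\geq\tfrac14c_*E\bE^{-1/2}\|\Psi\|^2-C\cD .
\]
Finally $\|\Psi\|_\cQ^2\leq C(\|\Psi\|^2+\cD)$ by \eqref{up}, and \eqref{ND} follows.
\end{proof}

\section{Criterion of smoothness for spectral measures}

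This part is abstract. We consider:
\begin{itemize}
\item a Hilbert space $\cQ$, densely embedded in a Hilbert space $\cH$ with $\|\cdot\|\leq\|\cdot\|_\cQ$, and a unitary group $U_s$ on $\cH$ which preserves $\cQ$;
\item open intervals $I$ and $\Sigma$, and nonnegative closed forms $h_\sigma$, $\sigma\in\Sigma$, with domain $\cQ$ and operators $\bH_\sigma$, such that $h_{s,\sigma}=U_s^*h_\sigma U_s$ is $C^\infty$ in $(s,\sigma)$ in the norm of bounded forms on $\cQ$;
\item a vector $\Phi\in\cH$ such that $\Phi_s=U_{-s}\Phi$ is $C^\infty$ in $s$.
\end{itemize}
The derivatives at $s=0$ are written $h^{(j)}_\sigma$ and $\Phi^{(j)}$.

The next statement plays the role of the criterion of \cite{BD2}, with \eqref{ND} in place of the invertibility of the carr\'e du champ. It is a version for forms of the theorem of \cite{JMP}. We give the proof because we need the parameter $\sigma$ and the polynomial dependence on $M$.

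\begin{Pro}\label{crit}
Assume that \eqref{ND} holds on $I\times\Sigma$ with some $\gamma\in\,]0,1]$, and that each $\partial_\sigma^lh_\sigma^{(j)}$ is bounded on $\Sigma$. Then the spectral measure of $\bH_\sigma$ at $\Phi$ has on $I$ a density $n(E,\sigma)$ which is $C^\infty$ on $I\times\Sigma$. If $M\geq1$ bounds $\|\partial_\sigma^lh^{(j)}_\sigma\|$ for $j\leq k+3$ and $l\leq k$, then
\[
\|n\|_{C^k(I\times\Sigma)}\leq C(k,\gamma)\,M^{2k+1}\max_{j\leq k+3}\|\Phi^{(j)}\|^2 .
\]
\end{Pro}

\begin{proof}
We omit the index $\sigma$. Let $p=k+2$ and, for real $\tau$,
\[
h[\tau]=\sum_{j=0}^p\frac{(i\tau)^j}{j!}\,h^{(j)},\qquad\Phi[\tau]=\sum_{j=0}^p\frac{(i\tau)^j}{j!}\,\Phi^{(j)} .
\]
For $0\leq\tau\leq1$ we have
\begin{equation}\label{taylor}
\|h[\tau]-h\|\leq2\tau M,\qquad\|\Im h[\tau]-\tau h^{(1)}\|\leq\tau^3M .
\end{equation}

{\it a) Invertibility.} Let $0<\tau\leq\tau_0=\gamma/(10M)$, and let $z=E-i\eta$ with $E\in I$ and $0\leq\eta\leq\gamma/10$. For $\Psi\in\cQ$ put $\Theta=(h[\tau]-z)\Psi$. By \eqref{taylor},
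\[
\|(h-E)\Psi\|_*\leq\|\Theta\|_*+\tfrac3{10}\gamma\|\Psi\|_\cQ .
\]
Taking the imaginary part of $\langle\Psi,\Theta\rangle$ and using \eqref{ND}, we obtain
\[
\|\Psi\|_\cQ\|\Theta\|_*\geq\tau h^{(1)}(\Psi)-\tau^3M\|\Psi\|_\cQ^2\geq\tau\Big(\frac\gamma2\|\Psi\|_\cQ^2-\frac2\gamma\|\Theta\|_*^2\Big).
\]
Hence $\|\Psi\|_\cQ\leq C(\gamma)\tau^{-1}\|\Theta\|_*$. The same argument applies to the adjoint $h[-\tau]-\bar z$, whose imaginary part has the opposite sign. So $R=(h[\tau]-z)^{-1}$ exists and
\begin{equation}\label{R}
\|R\|_{\cQ^*\to\cQ}\leq C(\gamma)/\tau .
\end{equation}
If $\eta>0$, then $R$ also exists at $\tau=0$, where it extends the resolvent of $\bH$. It is then smooth in $(\tau,z,\sigma)$ for $0\leq\tau\leq\tau_0$.

\medskip
{\it b) Integration by parts.} Let $\eta>0$ and $F(\tau)=\langle\Phi[-\tau],R\,\Phi[\tau]\rangle$. Define $F(s,\tau)$ in the same way, with all the derivatives taken at $s$ instead of $0$. These derivatives are $U_s^*h^{(j)}U_s$ and $U_{-s}\Phi^{(j)}$, so $F(s,\tau)$ does not depend on $s$. Thus $F'(\tau)=(\partial_\tau-i\partial_s)F(0,\tau)$. When $\partial_\tau-i\partial_s$ is applied to the Taylor polynomials, the sums telescope. For instance
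\[
(\partial_\tau-i\partial_s)h[\tau]=-i\,\frac{(i\tau)^p}{p!}\,h^{(p+1)} .
\]
We find
\[
F'(\tau)=i\,\frac{(i\tau)^p}{p!}\Big(\langle\Phi[-\tau],Rh^{(p+1)}R\,\Phi[\tau]\rangle-\langle\Phi^{(p+1)},R\,\Phi[\tau]\rangle-\langle\Phi[-\tau],R\,\Phi^{(p+1)}\rangle\Big).
\]

{\it c) Iteration.} Let $\partial$ be a derivative of order at most $k$ in $(z,\sigma)$, and let $L=\max_{j\leq k+3}\|\Phi^{(j)}\|^2$. Apart from the factor $\tau^p$, each term of $\partial F'(\tau)$ contains at most $k+2=p$ factors $R$ and at most $k+1$ forms of norm at most $3M$. By \eqref{R},
\[
|\partial F'(\tau)|\leq C(k,\gamma)M^{k+1}L,\qquad|\partial F(\tau_0)|\leq C(k,\gamma)\,\tau_0^{-k-1}M^kL .
\]
Integrating over $[0,\tau_0]$, we see that the Stieltjes transform
\[
S(z,\sigma)=F(0)=\langle\Phi,(\bH_\sigma-z)^{-1}\Phi\rangle
\]
satisfies $|\partial S|\leq C(k,\gamma)M^{2k+1}L$, uniformly for $0<\eta\leq\gamma/10$. This holds for every $k$, so $S$ extends smoothly to $\eta=0$ with the same bounds. The Stieltjes inversion formula gives the density $n(E,\sigma)=-\pi^{-1}\Im S(E-i0,\sigma)$.
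\end{proof}

\section{Application to the density of states}

We can now prove the main result. With $c_0$ as in Proposition \ref{nondeg}, let
\[
\cO=\big\{(E,m):\ E>0,\ 0\leq m<c_0E(1+E)^{-3/4}\big\}.
\]
This set contains $\{m\geq0,\ E>C_*(m+m^4)\}$ for a suitable $C_*$.

\begin{Th}\label{main}
Assume (U), in any dimension $d\geq1$. For each $g>0$ there is a function $n_g$, of class $C^\infty$ on $\cO$ up to the boundary $m=0$, such that for every $\lambda\geq0$ the density of states of \eqref{H} satisfies
\[
N(dE)=n_g(E,g\lambda)\,dE\qquad\mbox{on }\{E:(E,g\lambda)\in\cO\}.
\]
Every derivative of $n_g$ is bounded on each compact subset of $\cO$, uniformly in $g>0$.
\end{Th}

\begin{proof}
Let $I\times\Sigma$ be an open rectangle with compact closure in $\cO'$. For $K\geq1$ take $\theta=1/K$ and $\Phi=\varphi_K\1$. Then
\[
\Phi_s(y)=e^{-ds/2}\varphi_K(e^{-s}y)\,\1,
\]
and by scaling $\|\Phi^{(j)}\|^2\leq C_jK^d$. Lemma \ref{dil} and Proposition \ref{nondeg} show that Proposition \ref{crit} applies, with $\gamma$ independent of $K$ and $g$. By \eqref{bounds} and Lemma \ref{tail} we may take $M=C_{k,\delta}K^\delta$ for any $\delta>0$, and we choose $\delta=1/(2k+1)$. In view of Proposition \ref{rep} (ii), the measure $\mu_{K,1/K}$ with $m=\sigma^2$ has on $I$ a density $n^K(E,\sigma)$, and
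\begin{equation}\label{large}
\|n^K\|_{C^k(I\times\Sigma)}\leq C_kK^{d+1}\qquad\mbox{for every }k .
\end{equation}
The essential point is that the power of $K$ does not depend on $k$.

Let $\zeta\in C_c^\infty(I\times\Sigma)$ and $\delta_K=n^{2K}-n^K$. Lemma \ref{approx} and the embedding $H^3(\R^2)\subset C^1_b$ give the first of the following bounds, and \eqref{large} gives the second:
\[
\|\zeta\delta_K\|_{H^{-3}(\R^2)}\leq CK^{-1},\qquad\|\zeta\delta_K\|_{H^k(\R^2)}\leq C_kK^{d+1}.
\]
Given $l$, choose $k$ so large that $t=(l+3)/(k+3)$ satisfies $(d+2)t\leq1/2$. By interpolation,
\begin{equation}\label{small}
\|\zeta\delta_K\|_{H^l(\R^2)}\leq C_lK^{-(1-t)+(d+1)t}\leq C_lK^{-1/2}.
\end{equation}
Hence, along the powers of $2$, $n^K$ converges in $C^\infty(I\times\Sigma)$, with local bounds independent of $g$. By Lemma \ref{approx}, for each $\sigma$ the limit is the density of $N$ on $I$ when $g\lambda=\sigma^2$. These limits thus define a smooth function on $\cO'$, which is even in $\sigma$.

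It remains to pass from $\sigma$ to $m=\sigma^2$ near $0$. For an even smooth function $f$,
\[
\partial_mf=\frac{f'(\sigma)}{2\sigma}=\frac12\int_0^1f''(t\sigma)\,dt
\]
is again even and smooth. By induction the derivatives of order $l$ in $m$ extend continuously to $m=0$, and they are bounded in terms of those of order $2l$ in $\sigma$.
\end{proof}

\noindent{\bf Remarks:}\\
1- For small $m$ the threshold has the right order for bounds uniform in $g$. Indeed, let $g\to0$ with $m$ fixed. Formula \eqref{FK}, written for arbitrary times, shows that the Laplace transform of $N$ converges to that of the free density of states shifted by $m\|u\|_1$. This limit is not smooth at $E=m\|u\|_1$. Whether $N$ is smooth below the threshold at fixed $g$ and $\lambda$ is not decided here.\\
2- The theorem gives no information on the spectral type of $H_\omega$, and uses none. It applies for $d=1$, where the spectrum is pure point for compactly supported $u$ \cite{Stolz}, as well as for $d\geq3$, where it is expected to be absolutely continuous at these energies.

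\section{Applications}

\subsection{The expansion at low density or weak coupling}

Let $n_0(E)=(4\pi)^{-d/2}\Gamma(d/2)^{-1}E^{d/2-1}$ be the density of states of $-\Delta$. For $l\geq1$ put
\[
n_l(E;g)=\frac{g^l}{l!}\,\partial_m^ln_g(E,0).
\]

\begin{Cor}\label{expansion}
Assume (U), and let $I$ be a compact interval of $]0,+\infty[$. There is $m_I>0$ such that, for all $k\geq0$, $L\geq1$ and all $g>0$, $\lambda\geq0$ with $g\lambda\leq m_I$,
\[
\Big\|\frac{dN}{dE}-n_0-\sum_{l=1}^{L-1}\lambda^ln_l(\cdot\,;g)\Big\|_{C^k(I)}\leq C_{k,L}\,(g\lambda)^L .
\]
In particular the density of states converges to the free one in $C^\infty(I)$, at the rate $g\lambda$, as $g\lambda\to0$.
\end{Cor}

\begin{proof}
Choose $m_I$ such that $I\times[0,m_I]\subset\cO$, and apply Taylor's formula in $m$ to the function $n_g$ of Theorem \ref{main}.
\end{proof}

Klopp \cite{Klopp} obtained the low density expansion in the sense of distributions. Where his hypotheses and ours both hold, the coefficients agree by uniqueness. His expansion is then valid at each positive energy and may be differentiated term by term.

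\subsection{The analytic case}

\begin{Th}\label{analytic}
Assume (\=U), for instance $u(y)=(1+|y|^2)^{-\alpha/2}$ with $\alpha>d$. Then each point of $\cO$ has a complex neighbourhood, independent of $g$, to which $n_g$ extends holomorphically with a bound independent of $g$. In particular, for every compact interval $I\subset\,]0,+\infty[$ there is $m_I'>0$ such that
\[
\frac{dN}{dE}(E)=n_0(E)+\sum_{l\geq1}\lambda^ln_l(E;g)\qquad\mbox{for }E\in I,\ g\lambda\leq m_I',
\]
the series being uniformly convergent.
\end{Th}

\begin{proof}
We take $\theta=0$ and $\Phi=\varphi_K\1$, and work near a point $(E_0,\sigma_0)$ of $\cO'$. By \eqref{hs}, \eqref{vs} and (\=U), the form $h_{s,\sigma}$ extends holomorphically to a disc $|s|<s_0$. It is a polynomial in $\sigma$, and it is bounded uniformly in $g$ for bounded $\sigma$. The Gaussian vector $\Phi_s$ is holomorphic for $|s|\leq1/2$, with norm at most $CK^{d/2}$.

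The inequalities \eqref{taylor} hold for $h_{i\tau,\sigma}$ in place of $h[\tau]$, for small $\tau$ and with a fixed $M$. Step a) of Proposition \ref{crit} used nothing else about $h[\tau]$. It provides $\tau_0>0$, independent of $K$ and $g$, such that $h_{i\tau,\sigma}-z$ has an inverse of norm at most $C/\tau$ whenever $0<\tau\leq\tau_0$, $z=E-i\eta$ with $\eta\geq0$ small, and $(E,\sigma)$ is real and close to $(E_0,\sigma_0)$.

For $\eta>0$ the function $s\mapsto\langle\Phi_{\bar s},(h_{s,\sigma}-z)^{-1}\Phi_s\rangle$ is therefore holomorphic near the segment $[0,i\tau_0]$. It is constant for real $s$, so
\[
S(z,\sigma)=\langle\Phi_{-i\tau_0},(h_{i\tau_0,\sigma}-z)^{-1}\Phi_{i\tau_0}\rangle .
\]
By a Neumann series, the right side is holomorphic in $(z,\sigma)$ and bounded by $CK^d$ on a fixed bidisc centred at $(E_0,\sigma_0)$. The same then holds for the density of $\mu_{K,0}$, which extends as
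\[
n^K(z,\sigma)=\frac i{2\pi}\Big(S(z,\sigma)-\overline{S(\bar z,\bar\sigma)}\Big).
\]

Put $\delta_K=n^{2K}-n^K$. Cauchy's estimates give \eqref{large} on a smaller real square, and Lemma \ref{approx} holds with $\theta=0$. The proof of \eqref{small} then shows that $|\delta_K|\leq CK^{-1/2}$ on a product of two real segments centred at $E_0$ and $\sigma_0$. Fix $t<1$. In a disc slit along such a segment, the harmonic measure of the segment exceeds $t$ near the centre. Applying the two-constants theorem in each variable in turn, we get
\[
|\delta_K|\leq CK^{-t^2/2+d(1-t^2)}
\]
on a complex neighbourhood of $(E_0,\sigma_0)$ which does not depend on $K$ or $g$. For $t$ close to $1$ the exponent is negative, so $n^K$ converges uniformly there along the powers of $2$. By Lemma \ref{approx} the limit is a holomorphic extension of $n_g(E,\sigma^2)$.

When $\sigma_0=0$ this extension is even in $\sigma$, hence holomorphic in $m=\sigma^2$. When $\sigma_0\neq0$, $m$ is a local holomorphic coordinate. The last assertion follows by covering $I\times\{0\}$ with finitely many of these neighbourhoods.
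\end{proof}

\noindent{\bf Remark:} Under (\=U), Proposition \ref{crit} also applies with $\theta=0$ to $\Phi=\varphi\1$ for any Schwartz function $\varphi$. Its proof shows that the averaged Green function $\E\langle\varphi,(H_\omega-z)^{-1}\varphi\rangle$ has $C^\infty$ boundary values at the energies $E$ such that $(E,g\lambda)\in\cO$, with bounds which remain uniform as the disorder vanishes.

\end{document}
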